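# A Constant-Factor Approximation for Triangulated Surface Reconstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how to fit a surface with few triangles to points in the plane with given elevations. If the vertices of the surface are prescribed, the minimum error cannot be approximated unless P = NP (Arutyunova et al., SoCG 2022). If they are free, the task is the surface approximation problem of Agarwal and Suri (SODA 1994). Their polynomial-time algorithm loses a logarithmic factor in the number of triangles, and a constant factor was known only in quasi-polynomial time.

We obtain a constant factor in polynomial time. For any vertical tolerance, our surface has at most 32 times the minimum number of triangles. For the squared error, we compute a surface with at most $33k$ triangles that is at least as accurate as every surface with $k$ triangles. The main tool is a partition theorem: disjoint segments of arbitrary directions admit a recursive partition into polygons with at most 16 edges in which each segment is cut at most once. It also yields constant-factor approximations for red–blue separation by a simple polygon and for minimum convex partition of arbitrary point sets.

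## 1 Introduction

Triangulated surfaces are a standard model for terrains, sea levels and other measured functions of two variables. A useful model is both accurate and small.

Arutyunova et al. [4] studied such models for reconstructing the sea surface. In their setting the vertices are tide gauge stations, and a triangulation of the stations is fitted to satellite data. They proved that it is NP-hard to decide whether error zero is attainable. This rules out every multiplicative guarantee on the error unless P = NP.

It is therefore natural to keep the error optimal and to approximate the size, with the vertices placed freely. Agarwal and Suri [3] showed that this problem is NP-hard as well. If $c$ triangles suffice for a given vertical tolerance, their algorithm finds a surface with $O(c\log c)$ triangles. Bandyapadhyay, Bhowmick and Varadarajan [5] obtained $O(c)$ triangles in quasi-polynomial time. To our knowledge, no polynomial-time constant-factor approximation was known.

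**Our contribution:**

- We give a polynomial-time 32-approximation for the surface approximation problem, and a corresponding guarantee for the squared error (Theorem 1).
- We consider partitions of a point set into $k$ classes with disjoint convex hulls, where each class is fitted by one model from a given list. For arbitrary costs of points under models, we match the optimal cost with at most $2k$ classes (Theorem 2).
- We prove that disjoint segments admit a recursive partition into cells of constant complexity that cuts each segment at most once (Theorem 5). Its size is linear, which is impossible in general for binary space partitions.
- We show that, for $n$ stations, the optimal error in the setting of [4] can be matched in polynomial time with $O(n)$ additional vertices (Corollary 11).
- We replace logarithmic by constant approximation factors for red–blue separation, covering points by non-crossing segments, and minimum convex partition (Corollaries 12 and 13).

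Section 2 defines the problems and states the main results, and Section 3 reviews earlier work. Section 4 proves the partition theorem, and Section 5 turns it into an algorithm. Section 6 contains the applications, and Section 7 concludes. Three elementary lemmas are proved in the appendix.

## 2 The surface approximation problem

Let $\mathcal R\subset\mathbb Q^2$ be a set of $m$ *reference points* with values $h\colon\mathcal R\to\mathbb Q$. We make no general position assumption.

A *terrain* $D$ is a triangulation of a convex polygon containing $\mathcal R$, with a height at every vertex. Positions and heights of vertices are arbitrary real numbers. Linear interpolation in the triangles gives a continuous function $s_D$. The *size* of $D$ is its number of triangles, and its *error* is
$$\operatorname{Err}_D(\mathcal R)=\sum_{r\in\mathcal R}(s_D(r)-h(r))^2 .$$

**Theorem 1.** *The following tasks can be solved deterministically in polynomial time.*

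*(a) Given a rational $\mu\ge 0$, compute a terrain with $|s_D(r)-h(r)|\le\mu$ for all $r\in\mathcal R$ whose size is at most 32 times the minimum size of such a terrain.*

*(b) Given $k$, compute a terrain of size at most $33k$ whose error is at most that of every terrain of size at most $k$.*

We derive Theorem 1 from a planar problem. An *island partition* of $\mathcal R$ is a partition into classes with pairwise disjoint convex hulls. Its *size* is the number of classes. Suppose we are given a finite set $\Lambda$ of *labels* and costs $c(r,\lambda)\in\mathbb Q_{\ge0}\cup\{\infty\}$ for $r\in\mathcal R$ and $\lambda\in\Lambda$. A *labelled island partition* gives each class $A_i$ a label $\lambda_i$, and its *cost* is $\sum_i\sum_{r\in A_i}c(r,\lambda_i)$. Labels may be used repeatedly.

**Theorem 2.** *Given $\mathcal R$, $\Lambda$, $c$ and $k$, one can compute in polynomial time a labelled island partition of size at most $2k$ whose cost is at most that of every labelled island partition of size at most $k$.*

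In both theorems $k$ is part of the input, and the exponent of the running time is an absolute constant.

The next two lemmas translate between terrains and island partitions. Their proofs are in Appendix A.

**Lemma 3.** *Let a convex polygon be subdivided into $k$ convex faces. Every finite point set $A$ in the polygon has an island partition with at most one class per face. The class of a face is the intersection of $A$ with the half-planes bounding the face, each taken open or closed.*

**Lemma 4.** *Given an island partition $A_1,\dots,A_q$ of $\mathcal R$, one can compute in polynomial time pairwise disjoint convex polygons $Z_1,\dots,Z_q$ with $A_i\subset\operatorname{int}Z_i$ and at most $8q-2$ sides in total. Given also affine functions $\lambda_1,\dots,\lambda_q$, one can compute a terrain with at most $8q+1$ vertices and $16q-3$ triangles that agrees with $\lambda_i$ on $Z_i$ for all $i$.*

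## 3 Related works

**Surface approximation:** The algorithm of Agarwal and Suri [3] runs in $O(m^8)$ time. Agarwal and Desikan [2] gave a faster algorithm that uses $O(c^2\log^2c)$ triangles. The quasi-polynomial algorithm in [5] builds on the geometric separators of Adamaszek, Har-Peled and Wiese [1].

All reductions of this kind pass through a planar covering or partition problem, and we follow [3, 5] in this respect. As in [5], we represent a convex set by the segment between its leftmost and rightmost points. Lemma 4 is a simple variant of a theorem of Edelsbrunner, Robison and Shen [9].

**Separating and partitioning point sets:** Mitchell [13] gave logarithmic approximations for covering points by disjoint triangles and for separating red from blue points by a polygon with few edges. Grelier [12] adapted this method to covering points by non-crossing segments and to minimum convex partition. For minimum convex partition, constant factors were known when no three points are collinear. Dumitrescu, Har-Peled and Tóth [8], who allow Steiner points, asked whether this assumption can be dropped. Greedy algorithms for island partitions are analyzed in [6].

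**Recursive partitions:** The logarithmic factors above arise from cutting an optimal solution recursively by lines. For axis-parallel segments such binary space partitions have linear size [15]. For $k$ segments of arbitrary directions, Tóth [17] proved a lower bound of $\Omega(k\log k/\log\log k)$.

Our method is closest to the independent set algorithms of Mitchell [14] and Gálvez et al. [10] for rectangles, and of Grandoni et al. [11] for polygons with boundedly many edge directions. They use dynamic programming over polygons with few edges. Their cuts follow *fences* attached to the boundary and avoid certain protected objects. We adopt this form of cut. The new point is that a segment, once cut, can serve as its own fence, which removes any dependence on directions. We keep the cells simple by a tree argument in the spirit of Chazelle's polygon cutting theorem [7].

## 4 Disjoint segments need to be cut only once

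A *recursive partition* of a rectangle $B$ is a rooted binary tree of simple polygons, called *cells*. The root is $B$, and each inner cell is the union of its two children, which have disjoint interiors. An *edge* of a polygon is a maximal segment of its boundary.

**Theorem 5.** *Let $\Sigma$ be a set of $k$ pairwise disjoint closed segments in the interior of an axis-parallel rectangle $B$, and let their $2k$ endpoints have distinct $x$-coordinates. There are a recursive partition of $B$ and at most one* cut point *on each segment with the following properties.*

1. *Every cell has at most 16 edges. Each edge lies on a segment of $\Sigma$, on $\partial B$, or on the vertical line through an endpoint of a segment.*
2. *The relative interior of a vertical edge of a cell meets the segments of $\Sigma$ only in their endpoints and cut points.*
3. *There are at most $4k+1$ leaves. Each is a trapezoid with two vertical sides whose interior meets no segment.*

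We cut along segments and along vertical rays from their endpoints. A ray may cross a segment that lies entirely in the interior of the current cell, but it stops at every other segment. We must show that such rays suffice to keep the number of edges bounded.

### 4.1 Notation and local properties

The segments of $\Sigma$ and the top and bottom sides of $B$ are called *rails*. They are pairwise disjoint. A simple polygon $Q\subseteq B$ is *admissible* if each of its edges is vertical or lies on a rail. Two consecutive edges cannot both lie on rails, so vertical and non-vertical edges alternate. Let $\nu(Q)$ be the number of non-vertical edges. We will maintain $\nu(Q)\le8$.

A segment $s\in\Sigma$ *floats* in $Q$ if $s\subset\operatorname{int}Q$. If $s$ does not float, the closures of the components of $s\cap\operatorname{int}Q$ are its *fragments*. A fragment has at least one end on $\partial Q$. It is *spanning* if both ends lie on $\partial Q$. Otherwise, its end on $\partial Q$ is its *root*, and its other end is an endpoint of $s$.

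No fragment ends in the relative interior of a non-vertical edge, because the two would lie on the same rail and overlap. Moreover, fragments are pairwise disjoint. Indeed, two fragments could meet only at a point of $\partial Q$ with their common segment in $\operatorname{int}Q$ on both sides. This is impossible both on a non-vertical edge and in the relative interior of a vertical edge.

Now suppose that $Q$ has no spanning fragment. Let $U$ be $\operatorname{int}Q$ minus all fragments. Floating segments are not removed. The fragments are disjoint slits attached to $\partial Q$ at one end, so $U$ is connected.

A *door* is a maximal open vertical segment in $U$ that starts at an endpoint $p\in\partial U$ of a segment of $\Sigma$. Doors are pairwise disjoint, and each vertical line contains at most two of them.

The *cut* of a door is the following path. Take the closed door, and from each of its ends that lies in $\operatorname{int}Q$, follow the fragment containing that end to its root. The cut is a simple path through $\operatorname{int}Q$ between two distinct points of $\partial Q$. It therefore splits $Q$ into two admissible polygons.

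**Lemma 6.** *The doors divide $U$ into trapezoids with two vertical sides, each incident to at most four doors. The trapezoids and doors form the nodes and edges of a tree. The cut of a door separates the trapezoids of the two subtrees obtained by deleting that door.*

*Proof.* Remove the doors from $U$, and consider the interior angles of the remaining regions at a point $v\in\partial U$.

- If $v$ is an endpoint of a segment, neither vertical direction from $v$ points into a remaining region.
- If $v$ lies in the relative interior of a segment, this segment does not float. It is therefore disjoint from $U$, and it passes straight through $v$.
- Otherwise $v$ lies on $\partial B$ or in the relative interior of a vertical edge.

In each case all angles at $v$ are at most $\pi$. Hence every region is a convex admissible polygon. It has at most two vertical edges and its edges alternate, so it is a trapezoid. Each of its vertical sides contains at most two doors.

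The adjacency graph is connected because $U$ is. The cut of a door meets $U$ only in that door, and it separates the two incident trapezoids. Thus every door is a bridge, and the remaining claims follow. ∎

**Lemma 7.** *Suppose that $\nu(Q)\le 8$, that $Q$ has no spanning fragment, and that $Q$ has a door. Then the cut of some door splits $Q$ into polygons $Q_1,Q_2$ with $\nu(Q_1),\nu(Q_2)\le8$.*

*Proof.* Place one *mark* in the relative interior of each non-vertical edge of $Q$, avoiding the ends of doors. Each mark lies on the top or bottom side of exactly one trapezoid. Such a side carries at most one mark, since two edges of $Q$ on it would have a spanning fragment between them. So each trapezoid carries at most two marks.

Consider the cut of any door, and let $a_i$ be the number of marks on trapezoids in $Q_i$. Every non-vertical part of the cut contains an end of the door. Also, the cut can divide a non-vertical edge of $Q$ only at an end of the door. Hence every non-vertical edge of $Q_i$ contains either an end of the door or an entire edge of $Q$ with its mark. This gives
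$$\nu(Q_i)\le a_i+2,\qquad a_1+a_2=\nu(Q).$$

If $\nu(Q)\le6$, every door works. If $\nu(Q)\in\{7,8\}$, every door with $a_1,a_2\ge2$ works. Suppose there is no such door. Then each edge of the tree has a side with at most one mark, and we direct the edge away from that side. The tree has a sink. The sink carries at most two marks, and each of its at most four branches carries at most one. Thus $\nu(Q)\le6$, a contradiction. ∎

### 4.2 The construction

*Proof of Theorem 5.* Start with $B$, and treat each current cell $Q$ by the first rule that applies.

**Rule 1: $Q$ has a spanning fragment.** Cut along it. Each child has at least two non-vertical edges, so it receives at least one non-vertical edge of $Q$. Each child thus loses at least one such edge and gains at most one, and $\nu$ does not increase.

**Rule 2: $Q$ has a door.** Use the cut from Lemma 7.

**Rule 3: Some segment floats in $Q$.** As Rules 1 and 2 do not apply, $Q$ has no fragments, because the free end of a fragment would create doors. By Lemma 6, $Q$ is a trapezoid. Cut it into two trapezoids along the vertical line through an endpoint $p$ of a floating segment.

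If no rule applies, $Q$ is a trapezoid whose interior meets no segment, and it becomes a leaf.

All cuts lie on the segments and on the vertical lines through their endpoints. There are finitely many polygons with such edges, so the process ends. All cells are admissible with $\nu\le8$, which proves Property 1.

Call the doors used in Rule 2, and the two open halves above and below $p$ of a cut in Rule 3, *walls*. Once drawn, a wall never meets the interior of a current cell. Hence each endpoint $p$ emits at most one wall upwards and one downwards. Endpoints have distinct $x$-coordinates. So the relative interior of a vertical edge that is not on $\partial B$ is covered by one endpoint $p$ and its walls.

When a wall is drawn, it crosses only segments that float in the current cell. Such a segment afterwards meets a cell boundary and never floats again. It is therefore crossed by at most one wall, and we take this crossing as its cut point. This proves Property 2.

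Finally, we count the corners of the leaves. There is one at each corner of $B$. There are at most two at each of the $2k$ endpoints, at most two at the far end of each of the at most $4k$ walls, and at most four at each cut point. The total is at most $16k+4$, so there are at most $4k+1$ leaves. ∎

## 5 Island partition optimization

We now prove Theorem 2, where we may assume $k\le m$. We encode island partitions as labellings of a line arrangement that satisfy local conditions. Theorem 5 then shows that some good labelling can be assembled from parts whose boundaries have short descriptions.

### 5.1 The arrangement

After a shear, the points of $\mathcal R$ have distinct $x$-coordinates. Choose a rational $\delta>0$ of polynomial bit length such that $2\delta$ is smaller than

- every difference between the $x$-coordinates of two points of $\mathcal R$, and
- every positive distance from a point of $\mathcal R$ to a segment with endpoints in $\mathcal R$.

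Let $\Diamond=\{(x,y):|x|+|y|\le1\}$. For a nonempty set $A\subseteq\mathcal R$, define
$$P(A)=\operatorname{conv}(A)+\delta\Diamond,\qquad P'(A)=\operatorname{conv}(A)+\tfrac{\delta}{2}\Diamond .$$
The distance between two disjoint convex hulls is attained at a vertex of one of them. Hence $P(A)$ and $P(A')$ are disjoint whenever $\operatorname{conv}(A)$ and $\operatorname{conv}(A')$ are.

Let $B$ be an axis-parallel rectangle with $P(\mathcal R)$ in its interior. Let $V$ be the set of vertices of all diamonds $r+\delta\Diamond$ and $r+\frac\delta2\Diamond$ with $r\in\mathcal R$. Take all lines through two points of $V$ and the lines through the sides of $B$. Add a vertical line through each of their crossings, and call the resulting set of $O(m^4)$ lines $L$.

In this section, *faces* are the closed two-dimensional faces of the arrangement of $L$ inside $B$. They are triangles or trapezoids, and every polygon $P'(A)$ is a union of faces. For each $r\in\mathcal R$ we fix a face $F_r$ containing $r$.

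A *labelling* assigns to each face either a label from $\Lambda$ or *blank*. Its cost is the sum over $r\in\mathcal R$ of the cost of $r$ under the label of $F_r$, where blank costs $\infty$.

A labelling is *valid at a vertex* $v$ if the non-blank faces containing $v$ have a common label, and their union is empty or coincides near $v$ with a convex set. We call $v$ a *leader* if it is the lexicographically smallest point of this union. A labelling is *valid* if it is valid at all vertices and all faces meeting $\partial B$ are blank. Its *pieces* are the components of the union of the non-blank faces.

**Lemma 8.** *A valid labelling with finite cost and $j$ leaders yields a labelled island partition with the same cost and size at most $j$.*

*Proof.* Each piece is closed, connected and locally convex, and hence convex by Tietze's theorem [16]. Touching faces share a vertex, so each piece has a single label. By convexity, the only leader of a piece is its lexicographically smallest point. Thus there are $j$ pairwise disjoint convex pieces. They cover $\mathcal R$ because the cost is finite, and they induce the required partition. ∎

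### 5.2 A labelling with simple boundaries

**Lemma 9.** *For every labelled island partition of size at most $k$ there is a valid labelling with the same cost and at most $2k$ pieces, together with a recursive partition of $B$ such that*

- *every cell is a union of faces and has at most 16 edges,*
- *every leaf is a single face, and*
- *every edge of every cell meets at most four pieces.*

*Proof.* For each class $A_i$, let $s_i$ be the segment from the leftmost to the rightmost point of $P(A_i)$. These segments are pairwise disjoint, and their endpoints lie in $V$ and have distinct $x$-coordinates. Apply Theorem 5 to them. By Property 1, all cells are unions of faces. Note that $s_i$ is the only rail meeting $P(A_i)$.

If $s_i$ has a cut point, split $A_i$ by the vertical line through this point. For each resulting nonempty class $A$, use $P'(A)$ as a piece, with the label of the original class. Leave all other faces blank.

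Every endpoint and every cut point has horizontal distance at least $\delta$ from all points of $\mathcal R$. Hence the pieces from $A_i$ avoid the vertical lines through the endpoints and the cut point of $s_i$. They also lie in $P(A_i)$. So all pieces are pairwise disjoint, and the labelling is valid. Each reference point lies in the interior of its piece, so the cost is unchanged.

Call a vertical segment *clean* if both its ends lie on rails and its relative interior meets the segments $s_i$ only in their endpoints and cut points.

*Claim. If a clean segment $e$ meets a piece from $A_i$, then an end of $e$ lies on $s_i$.*

To see this, let $z\in e$ lie in the piece. The vertical line through $z$ meets $s_i$ in a point $w$, which is neither an endpoint nor the cut point of $s_i$. So $w$ is not in the relative interior of $e$, and the segment $\overline{zw}$ contains an end of $e$. This end lies on a rail and in $P(A_i)$, hence on $s_i$. The claim follows.

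Vertical edges of cells are clean by Property 2, so they meet pieces from at most two original classes. A non-vertical edge lies on $\partial B$ or on some $s_i\subset P(A_i)$, so it meets pieces from at most one original class. In both cases the edge meets at most four pieces.

A leaf trapezoid is a union of clean segments between the same two rails. By the claim, the entire trapezoid meets at most four pieces. We subdivide it into single faces, one cut at a time, first by the vertical lines of $L$ and then by the others. No two lines cross between consecutive vertical lines, so all new cells have at most four edges. ∎

The *rim* of a cell $Q$ is the set of faces in $Q$ that meet $\partial Q$. A piece may have many sides, but only a few of them affect the rim. The following lemma is proved in Appendix A.

**Lemma 10.** *Let $P$ be a convex polygon that is a union of faces, and let $e$ be a segment meeting $P$. There is an intersection $P_e$ of at most four closed half-planes bounded by lines of $L$ such that a face meeting $e$ lies in $P$ if and only if it lies in $P_e$.*

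A *signature* of $Q$ is a labelling of its rim that has a description of the following form. For each edge $e$ of $Q$ we are given at most four labelled sets, each an intersection of at most four closed half-planes bounded by lines of $L$. A rim face meeting $e$ has the label of a set that contains it, and is blank if there is no such set.

A cell with at most 16 edges has $(m|\Lambda|)^{O(1)}$ signatures, and we can list them by trying all descriptions. By Lemma 10, the labelling of Lemma 9 induces a signature on every cell of its recursive partition.

### 5.3 The dynamic program

*Proof of Theorem 2.* Let $\mathcal Q$ be the set of all simple polygons that are unions of faces and have at most 16 edges. We can list it in polynomial time, since each such polygon is specified by a sequence of at most 16 lines of $L$.

We compute an entry $T[Q,\sigma,j]$ for each $Q\in\mathcal Q$, each signature $\sigma$ of $Q$ and each $0\le j\le2k$. We maintain the following invariant. A finite entry is the cost of a stored labelling of the faces in $Q$ that extends $\sigma$, is valid at all vertices in $\operatorname{int}Q$, and has $j$ leaders in $\operatorname{int}Q$. Here the cost counts the points $r$ with $F_r\subseteq Q$.

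If $Q$ is a single face, $\sigma$ determines the labelling. We store its cost for $j=0$ and $\infty$ for $j>0$.

We process the other polygons by increasing number of faces. Consider all ways to write $Q=Q_1\cup Q_2$ with $Q_1,Q_2\in\mathcal Q$ having disjoint interiors, and all signatures $\sigma_1,\sigma_2$ of $Q_1,Q_2$.

Every rim face of $Q$ is a rim face of $Q_1$ or $Q_2$, so we can test whether $\sigma_1$ and $\sigma_2$ agree with $\sigma$. Call a vertex *new* if it is interior to $Q$ but to neither $Q_1$ nor $Q_2$. Every face containing a new vertex is also a rim face of $Q_1$ or $Q_2$. So we can test validity at all new vertices and count the number $j_0$ of leaders among them. We set
$$T[Q,\sigma,j]=\min\bigl(T[Q_1,\sigma_1,j_1]+T[Q_2,\sigma_2,j_2]\bigr),$$
where the minimum ranges over all choices that pass both tests and satisfy $j_0+j_1+j_2=j$. An empty minimum is $\infty$. This preserves the invariant.

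Finally, we take the cheapest entry for $B$ with the all-blank signature. If it is finite, Lemma 8 turns it into a labelled island partition of size at most $2k$.

To bound its cost, apply Lemma 9 to an optimal labelled island partition of size at most $k$. Consider any cell $Q$ of the resulting recursive partition, with the signature and the number of interior leaders induced by that labelling. By induction from the leaves, the corresponding entry is at most the cost of the labelling within $Q$. At the root, this bounds the cost of our solution by the optimum. If the optimum is infinite, any partition with one class suffices.

The table and the number of choices per entry have size $(m|\Lambda|)^{O(1)}$, and all numbers have polynomial bit length. ∎

## 6 Applications

### 6.1 Surface approximation

*Proof of Theorem 1(a).* We use affine functions as labels. The cost $c(r,\lambda)$ is $0$ if $|\lambda(r)-h(r)|\le\mu$ and $\infty$ otherwise. For every consistent system of at most three equations of the form $\lambda(r)=h(r)\pm\mu$, we put one solution into $\Lambda$. This gives $O(m^3)$ labels.

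Suppose some affine function fits a nonempty set $A\subseteq\mathcal R$ within $\mu$. The functions that do so form a nonempty polyhedron in $\mathbb R^3$. A minimal face of this polyhedron is the full solution set of one of our systems. So some label also fits $A$ within $\mu$.

Let $k^*$ be the minimum size of a feasible terrain. By Lemma 3 there is a labelled island partition with cost zero and size at most $k^*$. Run the algorithm of Theorem 2 for $k=1,2,\dots$ until it returns cost zero. The result has size at most $2k^*$, and Lemma 4 turns it into a feasible terrain with fewer than $32k^*$ triangles. ∎

*Proof of Theorem 1(b).* Fix an integer $t\ge1$. List the $m^{O(t)}$ subsets of $\mathcal R$ that are cut out by at most $t+2$ open or closed half-planes. For each of them, put a least-squares affine fit into $\Lambda$. Let $c(r,\lambda)=(\lambda(r)-h(r))^2$.

Let $D$ be any terrain of size at most $k$. By Lemma 3 there is an island partition $A_1,\dots,A_q$ with $q\le k$ such that $s_D$ agrees with an affine function on each class. Take the polygons $Z_i$ from Lemma 4, and let $Z_i$ have $v_i$ sides. Diagonals from one vertex divide $Z_i$ into
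$$\left\lceil\frac{v_i-2}{t}\right\rceil\le1+\frac{v_i-3}{t}$$
convex polygons with at most $t+2$ sides each. Since $\sum_i v_i\le 8q$, there are at most $(1+5/t)k$ polygons in total.

Refine each $A_i$ by applying Lemma 3 to the subdivision of $Z_i$. Since $\mathcal R\cap Z_i=A_i$, every new class is on our list. Its least-squares fit is at least as accurate on it as $s_D$. So there is a labelled island partition of size at most $\lfloor(1+5/t)k\rfloor$ and cost at most $\operatorname{Err}_D(\mathcal R)$.

Theorem 2 finds one of size at most $(2+10/t)k$ and no larger cost. For $t=160$, Lemma 4 turns it into a terrain with the same error and at most $33k$ triangles. ∎

If continuity is not required, we can omit the last step. For every fixed $\varepsilon>0$, we then match the least-squares error of $k$ convex affine pieces with at most $(2+\varepsilon)k$ pieces.

### 6.2 Sea surface reconstruction

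In the setting of [4] we are also given a set $\mathcal S$ of $n$ stations with measurements $f$, where $\mathcal R\subset\operatorname{conv}(\mathcal S)$. Let $\mathfrak T$ be a set of permitted triangles on $\mathcal S$ from which at least one triangulation of $\mathcal S$ can be formed. Examples are all triangles, or all triangles up to a given Delaunay order. Let $s_T$ be the affine function interpolating $f$ at the vertices of $T$.

**Corollary 11.** *One can compute in polynomial time a terrain whose vertices are the stations, with heights $f$, and at most $32n$ further points, and whose error is at most that of every triangulation of $\mathcal S$ with triangles from $\mathfrak T$.*

*Proof.* Use the point set $\mathcal R\cup\mathcal S$ and the labels $\mathfrak T$. Under label $T$, a reference point $r$ costs $(s_T(r)-h(r))^2$ if $r\in T$ and $\infty$ otherwise. A station costs $0$ if it is a vertex of $T$ and $\infty$ otherwise. For a point in both sets we add the two costs.

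A permitted triangulation has fewer than $2n$ triangles. By Lemma 3 it gives a labelled island partition whose cost is its error. Theorem 2 finds one with $q<4n$ classes and no larger cost. Lemma 4 turns this into a terrain with at most $8q+1\le32n$ vertices that agrees with $f$ on $\mathcal S$. Inserting the stations as vertices does not change the surface. ∎

By the hardness result in [4], additional vertices are unavoidable here unless P = NP. Each new height is a fixed linear combination of at most three station values, so the model can be reused with measurements from another epoch. To train on several epochs, it suffices to sum their costs.

### 6.3 Separation and convex partitions

With colours as labels, Theorem 2 is a 2-approximation for partitioning coloured points into the fewest monochromatic islands, the problem studied in [6].

**Corollary 12.** *Given disjoint finite sets of red and blue points, one can compute in polynomial time a simple polygon that has all red points in its interior and all blue points in its exterior, and whose number of edges is within a constant factor of the minimum.*

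*Proof.* Let an optimal polygon have $k$ edges. Triangulate an enclosing triangle so that these edges are used. This gives $2k+1$ triangles, none of which contains points of both colours. By Lemma 3 and Theorem 2 we can compute a monochromatic island partition of size $O(k)$.

Take the polygons $Z_i$ from Lemma 4. Extend their sides to a triangulation of their vertices, and delete the diagonals inside the $Z_i$. The remaining plane graph is connected and avoids all input points. Contract each red polygon and choose a spanning tree.

The union of the red polygons and the tree edges is connected and has no holes. It contains all red points and no blue point. Walk around it, replacing each corner by at most two sufficiently close points outside it. This yields a separating simple polygon with $O(k)$ edges. ∎

Segments are *non-crossing* if their relative interiors are disjoint. A *convex partition* of a point set subdivides its convex hull into convex polygons that have vertices in the set and no point of the set in their interiors. A *convex tiling* may use arbitrary vertices.

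We use the following theorem of Grelier [12]. Suppose the points in the interior of the hull are covered by at most $\alpha$ times the minimum number of non-crossing segments. Then one can compute in quadratic time a convex partition whose number of faces is at most $24\alpha$ times that of a minimum convex tiling, and hence of a minimum convex partition.

**Corollary 13.** *Covering points by the fewest non-crossing segments has a polynomial-time 2-approximation. Minimum convex partition and minimum convex tiling of arbitrary planar point sets have polynomial-time 48-approximations.*

*Proof.* Consider a cover by $k$ non-crossing segments. Assign each point to the segment that contains it in its relative interior, if there is one, and otherwise to any segment ending at it. The hull of a class contains an endpoint of its segment only if that endpoint belongs to the class. Hence the hulls are pairwise disjoint.

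Now apply Theorem 2 with the lines through two input points as labels. A point costs $0$ on its line and $\infty$ elsewhere. We obtain a cover by at most $2k$ disjoint segments. The second statement follows from Grelier's theorem with $\alpha=2$. ∎

## 7 Conclusion

We have shown that a triangulated surface can be fitted to sample points in polynomial time with no loss in accuracy and a constant-factor loss in size. The result rests on a recursive partition whose cells have constant complexity and which cuts each segment at most once.

The exponent of our running time is very large, so a practical algorithm will need further ideas. We do not know whether the factor 2 in Theorem 2 can be reduced to $1+\varepsilon$ in polynomial time. Our guarantees also concern the error at finitely many reference points. It remains open whether they extend to simplifying a given polyhedral terrain when the tolerance must hold everywhere.

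## A Missing proofs of Sections 2 and 5

*Proof of Lemma 3.* Fix an interior point $z$ of the polygon that lies on no line through a side of a face. Assign each point $p$ of the polygon to the unique face whose interior contains $p+t(z-p)$ for all sufficiently small $t>0$.

The points assigned to a face form the intersection of its bounding half-planes, where a half-plane is closed if it contains $z$ and open otherwise. These sets are convex and pairwise disjoint. Their nonempty intersections with $A$ form the required island partition. ∎

*Proof of Lemma 4.* We use the shear, the rectangle $B$ and the disjoint polygons $P_i=P(A_i)$ from Section 5.1. Consider these $q$ polygons together with the top and bottom sides of $B$. Two of these sets are *neighbours* if they are consecutive along some vertical line.

Draw one vertical connection for each pair of neighbours and contract each set to a point. This shows that the neighbour graph is planar, so it has at most $3(q+2)-6=3q$ edges.

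For neighbouring polygons $P_i,P_j$, choose disjoint closed half-planes containing them, and assign them to $i$ and $j$ respectively. If $P_i$ is a neighbour of a side of $B$, assign to $i$ the half-plane of that side which contains $B$. Let $Z_i$ be the intersection of the half-planes assigned to $i$ with the vertical slab spanned by $P_i$.

Then $Z_i$ is a bounded convex polygon containing $P_i$. At least two edges of the graph involve a side of $B$. So the total number of sides is at most $(6q-2)+2q=8q-2$.

A vertical line meets $Z_i$ exactly when it meets $P_i$. If $P_i$ and $P_j$ are consecutive on this line, then $Z_i$ and $Z_j$ meet it in disjoint intervals in the same order. Hence all $Z_i$ are pairwise disjoint.

Enclose the $Z_i$ in the interior of a large triangle, and triangulate it using all their vertices and sides. With at most $8q-2$ interior vertices, there are at most $2(8q-2)+1=16q-3$ triangles. Give the vertices of $Z_i$ the heights prescribed by $\lambda_i$, and give the three outer vertices height zero. The resulting terrain agrees with $\lambda_i$ on $Z_i$. ∎

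*Proof of Lemma 10.* Write $e\cap P=\overline{uv}$, where $u=v$ is allowed. At most four sides of $P$ contain $u$ or $v$. Let $P_e$ be the intersection of their half-planes, or the whole plane if there are none. Clearly $P\subseteq P_e$.

If $e$ continues beyond $u$ or $v$, it leaves one of these half-planes there. So $e\cap P_e=\overline{uv}$. Moreover, any side of $P$ that meets $\overline{uv}$ contains $u$ or $v$. Therefore $P$ and $P_e$ coincide near every point of $\overline{uv}$.

Now let $F\subseteq P_e$ be a face that meets $e$. It does so at a point of $\overline{uv}$, and near this point $F$ lies in $P$. Since $P$ is a union of faces, $F\subseteq P$. ∎
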